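\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Spectral type of graphs associated to quadratic polynomials]{The spectral type of graphs associated to post-critically finite quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectral type of the Laplacian on the Schreier graphs of the iterated monodromy group of every post-critically finite polynomial $z^2+c$. Apart from the classical cases $c=0$ and $c=-2$ there are exactly two possibilities. If the critical point is periodic then the KNS spectral measure is atomic and almost every orbital Schreier graph has a basis of finitely supported eigenfunctions. If it is strictly preperiodic then the KNS measure, and the spectrum of almost every orbital Schreier graph, are purely singular continuous. In the second case we also prove, outside an explicit family of kneading sequences, that the spectrum is a Cantor set of Lebesgue measure zero. This includes $z^2+\ii$, for which the spectral problem was left open by Grigorchuk, Savchuk and \v Suni\'c.
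\end{abstract}
\maketitle

\section{Introduction}

Iterated monodromy groups of post-critically finite polynomials form one of the principal families of self-similar groups, and Nekrashevych~\cite{Nek} showed that their Schreier graphs are discrete models of Julia sets. In degree two, Bartholdi and Nekrashevych~\cite{BN} described all of these groups by automata that are read off from kneading sequences. Their spectral theory is much less complete. The polynomials $z^2$ and $z^2-2$ give lines, and beyond them the only quadratic example that seems to be understood is the Basilica group, which belongs to $z^2-1$. Brzoska, George, Jarvis, Rogers and Teplyaev~\cite{BGJRT} proved that its spectrum is a Cantor set and is pure point on a generic orbital Schreier graph; see also~\cite{ADMRT}. Bedford, Dang, Grigorchuk and Lyubich~\cite{BDGL} recently analyzed its two-dimensional renormalization map and showed that the Kesten--von-Neumann--Serre (KNS) measure is atomic, with a support of positive length.

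For the next example, $z^2+\ii$, Grigorchuk, Savchuk and \v Suni\'c~\cite{GSS} found a renormalization map in three variables but left the spectral problem unsolved. According to the survey~\cite{GS}, little is known about this map other than its formula. Each further polynomial brings a new map, so a treatment of the whole family calls for arguments that do not depend on iterating one.

Our main result, Theorem~\ref{thm:main}, is that the spectral type is decided by the orbit of the critical point. Let $z^2+c$ be post-critically finite with $c\neq0,-2$. If $0$ is periodic, the KNS measure is atomic and the Laplacian on almost every orbital Schreier graph has a basis of finitely supported eigenfunctions. If $0$ is strictly preperiodic, the KNS measure and the spectrum on almost every orbital Schreier graph are purely singular continuous. By comparison, the KNS measures of the classical examples treated in~\cite{DGL} are atomic or absolutely continuous. In the preperiodic case we further prove that the spectrum is a Cantor set of Lebesgue measure zero, provided that the kneading sequence is not of the special form in Definition~\ref{def:cheb}. This applies to $z^2+\ii$.

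The sections are organized in the following way.
\begin{itemize}
\item Section~\ref{sec:graphs} introduces the groups, the graphs $\Gamma_n$ and their Laplacians, and describes how $\Gamma_{n+1}$ is assembled from two copies of $\Gamma_n$.
\item Section~\ref{sec:dyn} develops the tools for the preperiodic case. Proposition~\ref{prop:simple} factors the characteristic polynomials into irreducibles. We then study the decay of the Green's function between boundary points. The key fact is Proposition~\ref{prop:branch}: at almost every energy, two paths along which there is no decay cannot branch from one another.
\item Section~\ref{sec:KNS} shows that the KNS measure is singular continuous in the preperiodic case (Theorem~\ref{thm:KNS}).
\item Section~\ref{sec:cantor} contains the zero measure result (Theorem~\ref{thm:cantor}).
\item Section~\ref{sec:generic} treats generic orbital Schreier graphs. We prove completeness of the localized eigenfunctions in the periodic case and absence of eigenvalues in the preperiodic case, and deduce Theorem~\ref{thm:main}.
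\end{itemize}

The methods draw on three areas. From the theory of aperiodic order we take the strategy of showing that the spectrum lies where a Lyapunov exponent vanishes and that this set is null~\cite{BIST,Suto}; it was brought to linear Schreier graphs by Grigorchuk, Lenz and Nagnibeda~\cite{GLN}. Our graphs are not linear, and in place of Kotani theory we adapt the argument of Breimesser and Pearson~\cite{BP} and Remling~\cite{Rem} to a ray with finite decorations. The exclusion of eigenvalues is related to the reflection method of Jitomirskaya and Simon~\cite{JS}. From complex dynamics we take the substitution on pairs of post-critical points that underlies Thurston's algorithm for core entropy, see~\cite{Tio}. From analysis on fractals we take the use of local symmetries to produce a complete set of eigenfunctions~\cite{MT,Tep,BGJRT}.

\section{The graphs $\Gamma_n$ and their Laplacians}\label{sec:graphs}

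\subsection{The groups and their Schreier graphs}

The groups act on finite and right-infinite words in the alphabet $\{0,1\}$. We write $\bar a=1-a$ and denote by $[\xi]_n$ the prefix of length $n$ of $\xi=\xi_1\xi_2\dotsm$. Infinite words carry the uniform Bernoulli measure $d\xi$, which the groups preserve. There are two kinds of kneading sequence $\nu=\nu_1\nu_2\dotsm$.

A \emph{periodic} sequence $\nu=(\nu_1\dotsm\nu_{p-1}*)^\infty$ defines generators $s_1,\dotsc,s_p$ by
\[
s_1(0u)=1u,\quad s_1(1u)=0s_p(u),\quad s_{j+1}(\nu_ju)=\nu_js_j(u),\quad s_{j+1}(\bar\nu_ju)=\bar\nu_ju\quad(1\le j<p).
\]

A \emph{preperiodic} sequence is a non-periodic $\nu=\nu_1\dotsm\nu_l(\nu_{l+1}\dotsm\nu_{l+k})^\infty$. We take $l,k\ge1$ minimal, so that $\nu_l\ne\nu_{l+k}$. Put $P=\{1,\dotsc,l+k\}$ and define $\sigma:P\to P$ by $\sigma j=j+1$ for $j<l+k$ and $\sigma(l+k)=l+1$. The generators are involutions $s_j$, $j\in P$. The first of them changes the first letter of a word and nothing else. The others satisfy
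\[
s_{\sigma j}(\nu_ju)=\nu_js_j(u)\qquad(j\in P)
\]
and fix all words to which this rule does not apply.

By~\cite[Theorem~5.1]{BN}, the iterated monodromy group of a post-critically finite $z^2+c$ is the group defined in this way by its kneading sequence, which is periodic or preperiodic according as the critical point is. The cases $p=1$ and $l=k=1$ are $c=0$ and $c=-2$. They give the cyclic and dihedral groups, and \emph{we exclude them until Theorem~\ref{thm:main}}. Up to exchanging the letters, the Basilica group has $\nu=(0*)^\infty$ and $z^2+\ii$ has $\nu=0(01)^\infty$. Our proofs do not require that $\nu$ be realized by a polynomial.

Let $S$ be the set consisting of the generators and their inverses, and let $D=|S|$. The Schreier graph on words of length $n$ is $\Gamma_n$, and the orbital Schreier graph on the orbit of an infinite word $\xi$ is $\Gamma_\xi$. An \emph{$n$-cell} of $\Gamma_N$ or $\Gamma_\xi$ is a set $\{0,1\}^nu$ with a fixed suffix $u$. Cells are connected, as will be clear from Subsections~\ref{ss:per} and~\ref{ss:pre}.

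For a generator $s$ and a finite word $v$, the section $s|_v$ is defined by $s(vu)=s(v)\,s|_v(u)$. Each generator occurs exactly once on the right of the defining rules, so for each $n$ and $j$ there is exactly one pair $(s,v)$ with $|v|=n$ and $s|_v=s_j$. All other sections are trivial. We call the words $v$ and $s(v)$ arising from these pairs the \emph{boundary points} of $\Gamma_n$. There are at most $D$ of them, and away from them the edges of an $n$-cell are those of $\Gamma_n$.

\subsection{The Laplacian and the KNS measure}

The Laplacians $L_n$ on $\ell^2(\Gamma_n)$ and $L_\xi$ on $\ell^2(\Gamma_\xi)$ are given by
\[
Lf(x)=\sum_{s\in S}\bigl(f(x)-f(sx)\bigr).
\]
Their spectra lie in $J=[0,2D]$. Let $\mu_\xi$ be the spectral measure of $L_\xi$ at $\delta_\xi$, let $\chi_n$ be the normalized counting measure on the eigenvalues of $L_n$, and let $\Sigma$ be the closure of $\bigcup_n\spec L_n$. The next lemma is standard, see~\cite{BG,GZ}; the measure $\chi$ in it is the KNS spectral measure.

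\begin{lemma}\label{lem:basic}
The measures $\chi_n$ converge weakly to $\chi=\int\mu_\xi\,d\xi$, and the distribution functions of $\chi_n$ and $\chi$ differ by at most $D2^{-n}$. Moreover $\spec L_\xi=\supp\chi=\Sigma$ for every $\xi$.
\end{lemma}
\begin{proof}
The pointed graphs $(\Gamma_n,[\xi]_n)$ converge locally to $(\Gamma_\xi,\xi)$, so the spectral measure of $L_n$ at $[\xi]_n$ converges weakly to $\mu_\xi$. Averaging over $\xi$ gives $\chi_n\to\chi$. It also follows that every $\mu_\xi$ is supported in $\Sigma$, so $\Sigma$ contains $\spec L_\xi$ and $\supp\chi$. The difference between $L_N$ and the direct sum of copies of $L_n$ over the $n$-cells involves only boundary points. Its rank is thus at most $D2^{N-n}$, which gives the estimate.

Now lift an eigenfunction of $L_n$ with eigenvalue $\lambda$ to $\Gamma_m$ and normalize it. The result is bounded pointwise by $2^{-(m-n)/2}$. Hence, given $\epsilon>0$, for large $m$ every $f$ in the span of its copies on the $m$-cells of $\Gamma_N$ or $\Gamma_\xi$ satisfies $\|(L-\lambda)f\|\le\epsilon\|f\|$. Therefore $\lambda\in\spec L_\xi$ and $\chi([\lambda-\epsilon,\lambda+\epsilon])\ge2^{-m}$.
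\end{proof}

\subsection{The graphs for a periodic sequence}\label{ss:per}

Here indices are taken modulo $p$. Draw an edge from $v$ to $s_j(v)$ for each $v$ and $j$. The edges of $\Gamma_n$ are then partitioned into cycles of the generators, some of length one or two. Call an edge \emph{marked} if $s_j|_v$ is non-trivial. Each $s_j$ has one marked edge, with section $s_{j-n}$, and the cycle $M_n(j)$ containing it is called a marked cycle.

Deleting the last letter is a double covering $\Gamma_{n+1}\to\Gamma_n$, and $s_1$ is the only generator that changes a first letter. So, with $d\equiv n+1$, the cycle $M_n(d)$ is \emph{doubled}: its preimage is the single cycle $M_{n+1}(d)$. Every other cycle has one lift in each of the halves $\Gamma_n0$ and $\Gamma_n1$. For $j\ne d$ the cycle $M_{n+1}(j)$ is the lift of $M_n(j)$ with last letter $\epsilon_n(j)=\nu_{j-n-1}$.

It follows by induction that $\Gamma_n$ is a tree of cycles, meaning that the incidence graph of vertices and cycles is a tree. Removing the edges of a cycle leaves one component at each of its vertices, which we call the \emph{decoration} at that vertex. For $i\neq j$ let $t_n(j,i)$ be the vertex of $M_n(j)$ whose decoration contains $M_n(i)$. The two halves of $\Gamma_{n+1}$ are joined only through $M_{n+1}(d)$, so
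\begin{equation}\label{eq:t}
t_{n+1}(d,i)=t_n(d,i)\,\epsilon_n(i),\qquad t_{n+1}(j,i)=t_n(j,i')\,\epsilon_n(j)\quad(j\ne d),
\end{equation}
where $i'=i$ if $i\ne d$ and $\epsilon_n(i)=\epsilon_n(j)$, and $i'=d$ otherwise. The following is a discrete form of the fact that the critical value is an endpoint of the Hubbard tree.

\begin{lemma}\label{lem:root}
If $j\equiv n+1$ then $t_n(j,i)$ does not depend on $i$.
\end{lemma}
\begin{proof}
Let $\mathcal R_n(j)$ be the partition of $\{i:i\ne j\}$ into level sets of $t_n(j,\cdot)$. By~\eqref{eq:t}, when $M_n(j)$ is doubled $\mathcal R_{n+1}(j)$ is the common refinement of $\mathcal R_n(j)$ and the partition given by $\epsilon_n$. At other times it is the pullback of $\mathcal R_n(j)$ under $i\mapsto i'$. Both operations are monotone for the order of refinement, and both are unchanged by a simultaneous shift of $i$, $j$ and $n$. The second preserves the trivial partition.

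When it is first doubled, $M_n(j)$ is a loop and $\mathcal R_n(j)$ is trivial. If the partition is again trivial $p$ steps later, the lemma follows by induction. If not, then by shift invariance this is so for every $j$. Monotonicity makes $\mathcal R_n(j)$ non-trivial at every later doubling time, and therefore for all $n\ge p$. Then every marked cycle separates two others, which is impossible for finitely many nodes of a tree.
\end{proof}

\subsection{The graphs for a preperiodic sequence}\label{ss:pre}

Loops do not affect the Laplacian and we discard them. The remaining edges are
\begin{equation}\label{eq:edge}
\{\nu_t\dotsm\nu_10u,\ \nu_t\dotsm\nu_11u\},\qquad t\ge0,
\end{equation}
and such an edge comes from the single generator $s_{\sigma^t1}$. The boundary points of $\Gamma_n$ are $b_n(j)=\nu_{j+n-1}\dotsm\nu_j$ for $j\in P$, and they satisfy
\begin{equation}\label{eq:b}
b_{n+1}(j)=b_n(\sigma j)\,\nu_j.
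\end{equation}
The graph $\Gamma_{n+1}$ consists of $\Gamma_n0$, $\Gamma_n1$ and one edge from $b_n(1)0$ to $b_n(1)1$. Thus all the graphs are trees with degrees at most $D=|P|$, and changing the last letter is an automorphism of $\Gamma_{n+1}$, which we call the \emph{reflection}.

An edge~\eqref{eq:edge} with $t\ge n$ joins two $n$-cells at their copies of $b_n(j)$, where $j=\sigma^{t-n}1$. We call $j$ the \emph{index} of the edge. An $n$-cell meets at most one edge of each index, since the index determines both the vertex and the generator $s_{\sigma^nj}$.

\begin{lemma}\label{lem:W}
There is a word $W$, of length a positive multiple of $k$, such that every cell $\{0,1\}^nWu$ of an orbital Schreier graph is joined to its complement by a single edge, and this edge has index $1$.
\end{lemma}
\begin{proof}
By~\eqref{eq:edge} it suffices that no word $\nu_t\dotsm\nu_1$ with $t\ge1$ is a prefix of $W$ or has $W$ as a prefix. The cylinders defined by these words have measures $2^{-t}$. Since $l=k=1$ is excluded, $\nu_t=\nu_1$ for some $t\ge2$, so one cylinder is contained in another and their union has measure less than one. Hence a proportion of the words of length $R$, bounded below independently of $R$, have no such prefix. Only the words $b_R(j)$, at most $D$ in number, can be prefixes of some $\nu_t\dotsm\nu_1$. So $W$ exists for every large length $R$.
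\end{proof}

\section{Dynamics for the Green's function of $\Gamma_n$}\label{sec:dyn}

In this section and the next two, $\nu$ is preperiodic.

\subsection{Factorization of characteristic polynomials}

Let $\Pi_n$ be the projection onto $\delta_{b_n(1)}$. Splitting functions into their even and odd parts under the reflection gives $L_{n+1}\cong L_n\oplus(L_n+2\Pi_n)$. So the characteristic polynomial $c_n$ of $L_n$ satisfies
\[
c_n=\lambda\,\gamma_1\dotsm\gamma_n,\qquad\text{where }\gamma_{n+1}(\lambda)=\det(\lambda-L_n-2\Pi_n).
\]
For $z^2+\ii$ the first factors are $\lambda-2$, $\lambda^2-4\lambda+2$ and $\lambda^4-8\lambda^3+18\lambda^2-12\lambda+2$.

\begin{proposition}\label{prop:simple}
Every $\gamma_n$ is irreducible over $\mathbb Q$. All eigenvalues of $L_n$ are simple, and $\chi$ has no atoms.
\end{proposition}
\begin{proof}
Modulo $2$ we have $\gamma_{n+1}\equiv c_n$, so $\gamma_{n+1}\equiv\lambda^{2^n}$ by induction. Since $\det L_n=0$, the determinant of $L_n+2\Pi_n$ is twice a principal cofactor of $L_n$. By the matrix-tree theorem this cofactor is the number of spanning trees of $\Gamma_n$, which is one. Eisenstein's criterion now shows that $\gamma_{n+1}$ is irreducible. The $\gamma_n$ have distinct degrees and do not vanish at $0$, so $c_n$ has simple roots. By Lemma~\ref{lem:basic}, an atom of $\chi$ has mass at most $(2D+1)2^{-n}$ for every $n$.
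\end{proof}

\subsection{Green's functions on trees}

A Herglotz function is an analytic map $F$ of the upper half-plane $\mathbb C^+$ into itself. It has finite non-zero boundary values $F(\lambda)$ almost everywhere on $\mathbb R$. We need two classical consequences of the boundedness of $\arg F=\im\log F$.
\begin{enumerate}[(H1)]
\item The norm of $\log|F|$ in $L^2(J)$ is bounded in terms of $\bigl|\log|F(\ii)|\bigr|$, because harmonic conjugation is bounded in $L^2$.
\item If $F_n\to F$ locally uniformly and all are Herglotz, then $\arg F_n\to\arg F$ weak-$*$ in $L^\infty(\mathbb R)$, because the Poisson kernels span a dense subspace of $L^1$.
\end{enumerate}
We write $O(1)$ for a function of $\lambda\in J$ whose norm in $L^2(J)$ is bounded independently of the level and of the trees and vertices involved. By the Chebyshev inequality and the Borel--Cantelli lemma,
\begin{equation}\label{eq:BC}
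g_n=O(1)\quad\text{implies}\quad|g_n(\lambda)|\le n\ \text{ for all large $n$, for almost every $\lambda$}.
\end{equation}

Consider operators $Hf(x)=V(x)f(x)-\sum_{y\sim x}f(y)$ on trees with degrees at most $D$, where $|V|\le D+1$ and $\im V\le0$. This class contains our Laplacians and their compressions to subtrees. For $z\in\mathbb C^+$ the resolvent $G=(H-z)^{-1}$ has a symmetric kernel $G(x,y)$, and
\begin{equation}\label{eq:flux}
\im\langle\phi,G\phi\rangle=\sum_y\bigl(\im z-\im V(y)\bigr)|G\phi(y)|^2.
\end{equation}
For unit vectors $\phi$ the functions $F=\langle\phi,G\phi\rangle$ are therefore Herglotz, with $|F(\ii)|\le1$ and $\im F(\ii)\ge(2D+2)^{-2}$. Thus $\log|F|=O(1)$, and any sequence of such functions has a subsequence that converges locally uniformly to a Herglotz function.

If $y\sim x$, the \emph{branch} at $x$ with root $y$ is the component containing $y$ that remains when $x$ is deleted. Its \emph{$m$-function} $m_{xy}$ is the diagonal Green's function at $y$ of the compression of $H$ to the branch. The resolvent equation gives the familiar formulas
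\begin{equation}\label{eq:m}
m_{xy}=\frac{-1}{z-V(y)+\sum_{w\sim y,\,w\ne x}m_{yw}},\qquad \frac{G(w_0,w_n)}{G(w_0,w_0)}=m_{w_0w_1}\dotsm m_{w_{n-1}w_n},
\end{equation}
where $w_0,\dotsc,w_n$ is a simple path. In particular, if $w$ lies on the path $[x,y]$ then
\begin{equation}\label{eq:mult}
G(x,y)=G(x,w)G(w,y)/G(w,w).
\end{equation}
We measure decay by the function $h_H(x,y)=-\log|G(x,y;\lambda+\ii0)|$ of $\lambda\in J$.

\begin{lemma}\label{lem:h}
The following hold, with bounds depending on $s$.
\begin{enumerate}[(1)]
\item If $[x_1,y_1],\dotsc,[x_s,y_s]$ are disjoint subpaths of $[x,y]$, then
$h_H(x,y)\ge\sum_ih_H(x_i,y_i)-O(1)$.
\item Suppose the trees of $H$ and $H'$ have a common subtree $T$ containing $x$ and $y$. Suppose that, at all but $s$ vertices of $T$, the potentials agree and no edge of either tree leaves $T$. Then $h_H(x,y)=h_{H'}(x,y)+O(1)$.
\end{enumerate}
\end{lemma}
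\begin{proof}
By~\eqref{eq:mult}, $h_H$ is additive up to $O(1)$ when a path is divided at a vertex. For $x\ne y$, the function $2G(x,y)$ is the difference of the two functions $\langle\phi,G\phi\rangle$ with $\phi=(\delta_x\pm\delta_y)/\sqrt2$. So $h_H\ge-O(1)$ for every path, and (1) follows.

For (2), pass from $H$ to $H'$ by changing the potential and the branches outside $T$ at one vertex $v\in T$ at a time. Let $w$ be the point of $[x,y]$ nearest to $v$. The ratios $G(x,w)/G(w,w)$ and $G(w,y)/G(w,w)$ are products of $m$-functions of branches that are not changed. By~\eqref{eq:mult} the ratio $G(x,y)/G(w,w)$ is then unchanged, while $\log|G(w,w)|=O(1)$ both before and after the change.
\end{proof}

The next two lemmas will be played against each other. The first says that a limit of branches in which there is no decay has an $m$-function that is not real.

\begin{lemma}\label{lem:open}
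Let $H_n$ be operators on branches with roots $y_n$, whose $m$-functions converge locally uniformly to $m$. Suppose there are vertices $y_n'$ whose distance from $y_n$ tends to infinity and such that $h_{H_n}(y_n,y_n')\le O(1)$ on a set $A\subset J$. Then $\im m>0$ almost everywhere on $A$.
\end{lemma}
\begin{proof}
Add $-\ii$ to the potential at $y_n'$. (We use the lemma only for compressions of Laplacians, so the new operator is still in our class.) Let $\tilde G_n$ be the new resolvent and put $\tilde m_n=\tilde G_n(y_n,y_n)$. The Neumann series shows that $\tilde m_n\to m$ for large $|z|$, and hence locally uniformly on $\mathbb C^+$. By~\eqref{eq:flux} we have $\im\tilde m_n\ge|\tilde G_n(y_n,y_n')|^2$. Together with Lemma~\ref{lem:h}(2) this gives
\[
\log\sin\arg\tilde m_n=\log\im\tilde m_n-\log|\tilde m_n|\ge-O(1)\quad\text{on }A.
\]
Let $A'\subset A$ have positive measure. Since $\log\sin$ is concave, Jensen's inequality keeps the mean of $\arg\tilde m_n$ over $A'$ in a compact subset of $(0,\pi)$. By (H2) the mean of $\arg m$ over $A'$ lies in $(0,\pi)$. So the subsets of $A$ on which $\arg m=0$ or $\arg m=\pi$ are null.
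\end{proof}

The second is an adaptation of the theorem that right limits are reflectionless on the absolutely continuous spectrum~\cite{BP,Rem}. A \emph{side branch} of a path is a branch at one of its vertices that does not meet the path.

\begin{lemma}\label{lem:closed}
Let $V$ be real and let $w_0,w_1,\dotsc$ be a ray whose side branches at $w_1,w_2,\dotsc$ are all finite. Suppose $\im m_{w_0w_1}>0$ on a set $A$. If $m$ is a locally uniform limit of $m$-functions of side branches at vertices $w_{n_j}$ with $n_j\to\infty$, then $\im m=0$ almost everywhere on $A$.
\end{lemma}
\begin{proof}
For $n\ge1$ put $\alpha_n=m_{w_nw_{n+1}}$, and let $v_n$ be $z-V(w_n)$ plus the sum of the $m$-functions of the side branches at $w_n$. Each $v_n$ is a rational Herglotz function that is real on $\mathbb R$, and $\alpha_{n-1}=-1/(v_n+\alpha_n)$ by~\eqref{eq:m}, where $\alpha_0=m_{w_0w_1}$. Hence $\im\alpha_n>0$ almost everywhere on $A$. Given a constant $\omega\in\mathbb C^+$, define Herglotz functions by
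\[
\beta_1=\omega,\qquad\beta_{n+1}=-1/(v_n+\beta_n).
\]
Pass to a subsequence of the $n_j$ along which $\alpha_n$, $\beta_n$, $v_n$ converge to Herglotz functions $\alpha$, $\beta$, $v$. For $\im z\ge2$ the recursion for $\beta_n$ contracts distances by a factor of at least $4$. So one subsequence serves for all $\omega$, and $\beta$ does not depend on $\omega$.

Fix $\epsilon>0$, and let $A_\omega$ be the set of $\lambda\in A$ at which $\alpha_1+v_1$ is within hyperbolic distance $\epsilon$ of $-\bar\omega$. For real $\lambda$ the sequences $\alpha_n+v_n$ and $-\bar\beta_n$ both evolve by $\zeta\mapsto-1/(\zeta-v_n)$, which is a hyperbolic isometry. On $A_\omega$ they therefore stay within distance $\epsilon$. Real translations are also isometries, and $\arg$ is $1$-Lipschitz for the hyperbolic metric. Translating by a rational number $s$, or by $s-v_n$, we find that almost everywhere on $A_\omega$
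\begin{gather*}
|\arg(\alpha_n+v_n+s)+\arg(\beta_n-s)-\pi|\le\epsilon,\\
|\arg(\alpha_n+s)+\arg(\beta_n+v_n-s)-\pi|\le\epsilon.
\end{gather*}
By (H2) the same inequalities hold for $\alpha$, $\beta$, $v$. Countably many sets $A_\omega$ cover almost all of $A$, and $\epsilon$ is arbitrary. So almost everywhere on $A$ the limiting inequalities hold with $\epsilon=0$ for all rational $s$.

If $\zeta,\zeta'$ lie in the closed upper half-plane and $\arg(\zeta+s)+\arg(\zeta'-s)=\pi$ for all rational $s$, then $\im\zeta=\im\zeta'$. Indeed, if one of them is real then so is the other, and otherwise we take cotangents and compare the coefficients of $s$. Thus $\im\alpha+\im v=\im\beta$ and $\im\alpha=\im\beta+\im v$, which gives $\im v=0$. Finally $0\le\im m\le\im v$.
\end{proof}

\subsection{Dynamics for pairs of boundary points}

A \emph{pair} is a two-element subset $e=\{i,j\}$ of $P$. Let $I_n(e)$ be the path $[b_n(i),b_n(j)]$ in $\Gamma_n$ and let $h_n(e)=h_{L_n}(b_n(i),b_n(j))$.

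If $\nu_i=\nu_j$ we say that $e$ has the single \emph{child} $\{\sigma i,\sigma j\}$. If $\nu_i\ne\nu_j$ we say that $e$ \emph{splits} and has the two children $\{1,\sigma i\}$ and $\{1,\sigma j\}$. These are pairs, because $1\notin\sigma P$ and because $\sigma i=\sigma j$ only for the splitting pair $\{l,l+k\}$. Descendants are counted with multiplicity, and $e$ is its own descendant in generation zero.

By~\eqref{eq:b}, the path $I_{n+1}(e)$ consists of a copy of $I_n(e')$ for each child $e'$, joined by the central edge if $e$ splits. By induction, the $n$-cells met by $I_{n+t}(e)$ correspond to the descendants $e'$ of $e$ in generation $t$, and the path meets each cell in a copy of $I_n(e')$. In particular, the number of vertices of $I_t(e)$ is the size of generation $t$. The sequences $\nu_i\nu_{i+1}\dotsm$, $i\in P$, are distinct by minimality of $l$ and $k$, so every pair has a descendant that splits. It follows that
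\begin{equation}\label{eq:far}
\text{the length of $I_n(e)$ tends to infinity for every pair $e$.}
\end{equation}

Call a pair \emph{recurrent} if it occurs at least twice in some generation of its own descendants. Fix $q$ so that every recurrent pair occurs at least five times in its own generation $q$.

\begin{lemma}\label{lem:rec}
Let $\mathcal M$ be a set of pairs. Suppose that, from each $e\in\mathcal M$, the number of lines of descent of length $t$ that remain in $\mathcal M$ is unbounded in $t$. Then each $e\in\mathcal M$ has a recurrent descendant in $\mathcal M$. In particular every pair has a recurrent descendant.
\end{lemma}
\begin{proof}
In the directed graph of children on $\mathcal M$, pass to a descendant $e$ in a terminal strongly connected component. Some pair in this component occurs twice in one generation of descendants of $e$, and it has $e$ as a descendant.
\end{proof}

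A \emph{track} $\tau=(e,r)$ consists of a recurrent pair $e$ and a residue $r$ modulo $q$. We say that $(e',n)$ \emph{belongs} to $\tau$ if $e'$ is a descendant of $e$ in some generation $t$ with $n+t\equiv r$.

\begin{lemma}\label{lem:dich}
For each track $\tau=(e,r)$ there is a measurable set $Z_\tau\subset J$ with these properties.
\begin{enumerate}[(1)]
\item On $Z_\tau$ we have $h_n(e')\le O(1)$ for all $(e',n)$ belonging to $\tau$.
\item Almost everywhere on $J\setminus Z_\tau$ we have $h_n(e)/n\to\infty$ along $n\equiv r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A cell has at most $D$ boundary points, so Lemma~\ref{lem:h} gives $h_{n+q}(e)\ge5h_n(e)-g_n$ with $g_n=O(1)$. The functions $\hat g_n=\sum_{j\ge0}5^{-j-1}g_{n+jq}$ are also $O(1)$, and
\[
h_{n+q}(e)-\hat g_{n+q}\ge5\bigl(h_n(e)-\hat g_n\bigr).
\]
Let $Z_\tau$ be the set where $h_n(e)\le\hat g_n$ for all $n\equiv r$. Then (1) holds, because $h_n(e')\le h_{n+t}(e)+O(1)$ by Lemma~\ref{lem:h}. Off $Z_\tau$ the difference $h_n(e)-\hat g_n$ is positive for some $n\equiv r$ and grows exponentially from then on. So (2) follows from~\eqref{eq:BC}.
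\end{proof}

\begin{proposition}\label{prop:branch}
Let $\tau',\tau''$ be tracks, possibly equal, and let $e',e''$ be distinct pairs. Suppose there are infinitely many $n$ for which $(e',n)$ belongs to $\tau'$, $(e'',n)$ belongs to $\tau''$, and $I_n(e')$ meets $I_n(e'')$. Then $A=Z_{\tau'}\cap Z_{\tau''}$ has Lebesgue measure zero.
\end{proposition}
\begin{proof}
If two paths in a tree are at Hausdorff distance $d$, each endpoint of one is within $3d$ of an endpoint of the other. So by~\eqref{eq:far} the Hausdorff distance between $I_n(e')$ and $I_n(e'')$ tends to infinity. After exchanging the two pairs if necessary, we obtain for infinitely many of the given $n$ a subpath $[y_n,y_n']$ of $I_n(e'')$ with the following properties: it is disjoint from $I_n(e')$, the vertex $y_n$ is adjacent to $I_n(e')$, and its length tends to infinity.

Write $\tau'=(e,r)$. For each $N\equiv r$ the path $I_{N+q}(e)$ contains at least five copies of $I_N(e)$. Identify $\Gamma_N$ with the cell of $\Gamma_{N+q}$ that contains the third copy. The increasing union of these graphs is a tree $T$, which we equip with its Laplacian, and the union of the $I_N(e)$ is a bi-infinite path in $T$. At most $D$ edges of $T$ leave any $\Gamma_N$, so this path has at most $D$ infinite side branches. We may therefore choose a ray $w_0,w_1,\dotsc$ in the path whose side branches at $w_1,w_2,\dotsc$ are finite.

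For large $N$ the path from $w_1$ to the end of $I_N(e)$ on the ray is a subpath of $I_N(e)$. By Lemmas~\ref{lem:h} and~\ref{lem:dich}(1), its function $h$, computed in the branch at $w_0$ with root $w_1$, is at most $O(1)$ on $A$. Lemma~\ref{lem:open}, applied to this constant sequence of branches, gives $\im m_{w_0w_1}>0$ almost everywhere on $A$.

The ray contains arbitrarily remote copies of $I_N(e)$ for every $N\equiv r$. So for each of our values of $n$ it crosses some $n$-cell along a copy of $I_n(e')$, and we can choose these cells to tend to infinity. In such a cell the copy of $y_n$ is the root of a side branch $B_n$ of the ray, and $B_n$ contains the copy of $[y_n,y_n']$. By Lemmas~\ref{lem:h} and~\ref{lem:dich}(1) again,
\[
h_{B_n}(y_n,y_n')\le h_n(e'')+O(1)\le O(1)\quad\text{on }A.
\]
Let $m$ be a subsequential limit of the $m$-functions of the $B_n$. Almost everywhere on $A$, Lemma~\ref{lem:open} gives $\im m>0$ and Lemma~\ref{lem:closed} gives $\im m=0$. So $A$ is null.
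\end{proof}

\begin{corollary}\label{cor:distinct}
If a recurrent pair $e$ has a descendant with two distinct children, then $Z_{(e,r)}$ is null for every $r$.
\end{corollary}
\begin{proof}
If $e',e''$ are these children, then $(e',n)$ and $(e'',n)$ belong to $(e,r)$ for all $n$ in one residue class. Both $I_n(e')$ and $I_n(e'')$ contain $b_n(1)$.
\end{proof}

\begin{definition}\label{def:cheb}
The sequence $\nu$ is of \emph{Chebyshev type} if $k$ divides $l$ and $\nu_s=\nu_{s+l}$ for $1\le s<l$. Equivalently, $\nu=(ua)(u\bar a)^\infty$ for some word $u$ and letter $a$.
\end{definition}

This is the form taken by the kneading sequence of a polynomial that renormalizes to $z^2-2$.

\begin{proposition}\label{prop:null}
If $\nu$ is not of Chebyshev type then every $Z_\tau$ is null. For every preperiodic $\nu$, the intersection of all the $Z_\tau$ is null.
\end{proposition}
\begin{proof}
Suppose some pair has no descendant with two distinct children. Then $\{l,l+k\}$ is its only splitting descendant. The child $\{1,l+1\}$ of this pair evolves through the pairs $\{\sigma^t1,\sigma^t(l+1)\}$ until it splits, and at that time it equals $\{l,l+k\}$. Since $\sigma^t(l+1)>l$, this happens at $t=l-1$. Hence $k$ divides $l$, and the absence of earlier splitting says that $\nu_s=\nu_{s+l}$ for $s<l$. With Corollary~\ref{cor:distinct} this proves the first statement.

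It remains to prove the second for $\nu$ of Chebyshev type. Then $l\ge2$, because $l=k=1$ is excluded. In the rest of the proof congruences are modulo $l$. For $s\not\equiv0$ the letter $\nu_s$ depends only on the residue of $s$. There are two cases.

Suppose first that there is $\delta\not\equiv0$ such that $\nu_s=\nu_{s+\delta}$ whenever $s,s+\delta\not\equiv0$. Put $e_s=\{s,\sigma^ls\}$ for $1\le s\le l$, and read the subscript modulo $l$. For $s\not\equiv0$ the only child of $e_s$ is $e_{s+1}$, while $e_0=\{l,l+k\}$ has the child $e_1$ twice. So the $e_s$ are $l$ distinct recurrent pairs. Moreover $I_{n+1}(e_s)=I_n(e_{s+1})\nu_s$ for $s\not\equiv0$, and $I_{n+1}(e_0)$ contains both copies of $I_n(e_1)$. Starting from the one-point graph $\Gamma_0$, induction shows that $I_n(e_s)$ meets $I_n(e_{s+\delta})$ for all $n$ and $s$. By Proposition~\ref{prop:branch}, the set $Z_{(e_0,0)}\cap Z_{(e_\delta,0)}$ is null.

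Suppose now that there is no such $\delta$. Then $k=l$, since otherwise $\delta=k$ would serve. So $\sigma$ adds one to residues. Call $\{i,j\}$ \emph{mixed} if $i\not\equiv j$. If a mixed pair does not split, or if one of $i,j$ is congruent to $0$, then it has a mixed child with residues $i+1$ and $j+1$. Otherwise it has two distinct mixed children. Our assumption, applied to $\delta=j-i$, shows that the second alternative is reached within $l$ steps. By Lemma~\ref{lem:rec} there is a recurrent mixed pair, and Corollary~\ref{cor:distinct} applies to it.
\end{proof}

\section{Singularity of the KNS spectral measure}\label{sec:KNS}

Decay along a single track is enough to remove the absolutely continuous part $\chi_{ac}$ of the KNS measure. The reason is that, at many scales, the only route from a typical vertex to infinity follows that track.

\begin{lemma}\label{lem:ac}
For every track $\tau=(e,r)$ we have $\chi_{ac}(J\setminus Z_\tau)=0$.
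\end{lemma}
\begin{proof}
Let $n\equiv r$ with $n\ge q$. Write $G_n=(L_n-\lambda)^{-1}$ and $b=b_n(1)$. The path $I_n(e)$ contains five copies of $I_{n-q}(e)$ in distinct cells. At most one of them contains the point of $I_n(e)$ nearest to $b$, so the path from $b$ to one end of $I_n(e)$ contains two whole copies. Let $Q_n$ be the $(n-q)$-cell of the farther of these two, and let $y$ be the vertex of $Q_n$ nearest to $b$. By Lemma~\ref{lem:h} and~\eqref{eq:mult},
\[
h_{L_n}(y,b)\ge h_{n-q}(e)-O(1),\qquad G_n(x,b)=\frac{G_n(x,y)G_n(y,b)}{G_n(y,y)}\quad(x\in Q_n).
\]
The set of $\lambda$ within $4^{-n}$ of $\spec L_n$ has measure at most $2^{1-n}$. Combining the Borel--Cantelli lemma with~\eqref{eq:BC} and Lemma~\ref{lem:dich}(2), we find for almost every $\lambda\in J\setminus Z_\tau$ that, along $n\equiv r$,
\begin{equation}\label{eq:small}
\|G_n\|\le4^n\ \text{ for large $n$},\qquad\frac1n\log\max_{x\in Q_n}|G_n(x,b)|\to-\infty.
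\end{equation}

Say that $n\equiv r$ is \emph{good} for $\xi$ if $[\xi]_n\in Q_n$ and the next letters of $\xi$ spell the word $W$ of Lemma~\ref{lem:W}. This prescribes $q+|W|$ consecutive letters of $\xi$. So the probability that $[N,2N]$ contains no good $n$ is exponentially small in $N$. Let $X_M$ be the set of $\xi$ that have a good $n$ in $[N,2N]$ for every $N\ge M$. Its measure tends to one as $M\to\infty$.

Fix $\lambda$ satisfying~\eqref{eq:small}. Let $\xi\in X_M$ and let $n\in[N,2N]$ be good for $\xi$. Define $f$ to be $G_n(\cdot,[\xi]_n)$ on the $n$-cell of $\xi$ and zero elsewhere. The cell has only one outgoing edge $\{b,b'\}$, so
\[
(L_\xi-\lambda)f=\delta_\xi+f(b)(\delta_b-\delta_{b'}).
\]
Take $\eta=2^{-10N}$. For large $N$, uniformly in $\xi\in X_M$, the estimates~\eqref{eq:small} give
\[
\|(L_\xi-\lambda-\ii\eta)^{-1}\delta_\xi\|\le\|f\|+2|f(b)|/\eta\le16^N+1.
\]
Hence the measure $\chi^M=\int_{X_M}\mu_\xi\,d\xi$ satisfies
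\[
\int\frac{\eta\,d\chi^M(t)}{(t-\lambda)^2+\eta^2}\le2^{-10N}(16^N+1)^2\longrightarrow0.
\]
By Fatou's theorem on Poisson integrals, the absolutely continuous part of $\chi^M$ gives no mass to $J\setminus Z_\tau$. The lemma follows, since $\chi-\chi^M$ is a positive measure whose mass tends to zero.
\end{proof}

\begin{theorem}\label{thm:KNS}
For preperiodic $\nu$ the KNS measure is purely singular continuous.
\end{theorem}
\begin{proof}
There are finitely many tracks, so by Lemma~\ref{lem:ac} the measure $\chi_{ac}$ is carried by $\bigcap_\tau Z_\tau$. This set is null by Proposition~\ref{prop:null}. There are no atoms by Proposition~\ref{prop:simple}.
\end{proof}

\section{Cantor spectrum of measure zero}\label{sec:cantor}

When there is decay between all boundary points, the cells decouple and we are in a gap. The following criterion needs to be checked at only one level.

\begin{lemma}\label{lem:gap}
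Suppose that $\lambda\notin\spec L_n$ and that $G_n=(L_n-\lambda)^{-1}$ satisfies
\begin{equation}\label{eq:gap}
\bigl|1+2G_n(b_n(j),b_n(j))\bigr|>2\sum_{i\ne j}\bigl|G_n(b_n(i),b_n(j))\bigr|\qquad\text{for all }j\in P.
\end{equation}
Then $\lambda\notin\Sigma$.
\end{lemma}
\begin{proof}
The hypothesis is an open condition on $\lambda$ and the sets $\spec L_N$ increase with $N$. So it suffices to show that $\lambda\notin\spec L_N$ for $N>n$. Write $L_N=L'+B^*B$, where $L'$ is the direct sum of copies of $L_n$ over the $n$-cells and $Bf$ lists the differences of $f$ across the edges between cells. If $L_Nf=\lambda f$ then $f=-(L'-\lambda)^{-1}B^*Bf$, so $Bf$ is in the kernel of $1+B(L'-\lambda)^{-1}B^*$.

Consider the row of this matrix corresponding to an edge of index $j$. The modulus of the diagonal entry is the left side of~\eqref{eq:gap}. Each of the two adjacent cells meets at most one edge of each index, so the moduli of the other entries sum to at most the right side. The matrix is thus strictly diagonally dominant, and hence invertible. Therefore $Bf=0$ and $f=0$.
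\end{proof}

\begin{theorem}\label{thm:cantor}
If $\nu$ is preperiodic and not of Chebyshev type, then the spectrum $\Sigma$ of every orbital Schreier graph is a Cantor set of Lebesgue measure zero.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:null} and Lemma~\ref{lem:dich}(2), for almost every $\lambda\in J$ we have $h_n(e)/n\to\infty$ for all recurrent pairs $e$. An arbitrary pair $e$ has a recurrent descendant $e'$ in some generation $t$, and $h_n(e)\ge h_{n-t}(e')-O(1)$. By~\eqref{eq:BC} the same limit therefore holds for all pairs. So the right side of~\eqref{eq:gap} decays faster than any exponential.

The function $1+2G_n(b_n(j),b_n(j))$ is Herglotz, and its modulus at $\ii$ is bounded above and below. By (H1) and~\eqref{eq:BC}, for almost every $\lambda$ the left side of~\eqref{eq:gap} is at least $\exp(-n)$ for large $n$. Lemma~\ref{lem:gap} now shows that $\Sigma$ is null, and hence totally disconnected. It has no isolated points because it is the support of the non-atomic measure $\chi$.
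\end{proof}

Some hypothesis on $\nu$ is needed for zero measure, as the Basilica spectrum has positive measure~\cite{BDGL}. Our arguments do not settle the topology of $\Sigma$ in the remaining cases.

\begin{problem}
Determine whether $\Sigma$ is nowhere dense for all periodic sequences with $p\ge2$ and all sequences of Chebyshev type with $l\ge2$.
\end{problem}

\section{The spectral type of a generic orbital Schreier graph}\label{sec:generic}

We begin with periodic sequences, for which Lemma~\ref{lem:root} supplies local symmetries at all scales. Automorphisms in the next lemma may ignore the labels and directions of edges; they still commute with the Laplacian.

\begin{lemma}\label{lem:sym}
Let $\nu$ be periodic. For each $r\ge2$ there is a word $W_r$ of length $p+3$ with the following property. If $\xi_{(r-1)p}\dotsm\xi_{rp+2}=W_r$, then $\Gamma_\xi$ has an involutive automorphism $\Phi$ that moves finitely many vertices and for which $rp+1$ is the last position at which $\Phi\xi$ and $\xi$ differ.
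\end{lemma}
\begin{proof}
The cycle $C_r=M_{rp}(1)$ has length $2^r$. By Lemma~\ref{lem:root} the other marked cycles of $\Gamma_{rp}$ all lie in the decoration at a single vertex $t_r$ of $C_r$. By~\eqref{eq:t}, $t_r$ projects to $t_{r-1}$. If a decoration of $M_n(1)$ contains no marked cycle, then the decorations of $M_{n+1}(1)$ above it are copies of it and contain no marked cycle.

Let $C=M_{rp+1}(1)$. Number its vertices in order by $\mathbb Z/2^{r+1}\mathbb Z$, with $0$ above $t_r$. If $t$ is an odd multiple of $2^a$ with $a<r$, then $t$ projects to the vertex of $C_{a+1}$ opposite to $t_{a+1}$. So the decoration at $t$ contains no marked cycle, and up to isomorphism it depends only on $a$. Consequently $t\mapsto-t$ extends to an involutive automorphism $\Phi$ of $\Gamma_{rp+1}$ that is the identity on the decorations at $0$ and $2^r$. If $\Delta$ is the decoration of $C_r$ opposite to $t_r$, then $\Phi$ exchanges the decorations $\Delta0$ and $\Delta1$ at $\pm2^{r-1}$.

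The lift $C\bar\nu_{p-1}$ of $C$ is not marked. So for any infinite word $u$, appending $\bar\nu_{p-1}u$ reproduces all edges at the vertices moved by $\Phi$. This transfers $\Phi$ to an automorphism of an orbital Schreier graph which fixes all other vertices. It has the required property whenever $[\xi]_{rp}\in\Delta$ and $\xi_{rp+2}=\bar\nu_{p-1}$.

It remains to find a suffix that guarantees membership in $\Delta$. The cycle $C_{r-1}$ lies in the half of $\Gamma_{(r-1)p}$ with last letter $\nu_1$. The other half is attached through a different marked cycle, so it lies in the decoration at $t_{r-1}$. The vertex of $C_r$ opposite to $t_r$ is $t_{r-1}y\nu_{p-1}\dotsm\nu_1$ for some letter $y$. Its decoration $\Delta$ contains the decoration at $t_{r-1}$ with the same suffix appended. So we may take $W_r=\bar\nu_1\,y\,\nu_{p-1}\dotsm\nu_1\,0\,\bar\nu_{p-1}$.
\end{proof}

\begin{theorem}\label{thm:pp}
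Let $\nu$ be periodic. For almost every $\xi$ the space $\ell^2(\Gamma_\xi)$ has an orthonormal basis of finitely supported eigenfunctions of $L_\xi$. The KNS measure is purely atomic.
\end{theorem}
\begin{proof}
The conditions on $\xi$ in Lemma~\ref{lem:sym} have probability $2^{-p-3}$ and are independent as $r$ runs over the multiples of $3$. So almost every $\xi$ satisfies infinitely many of them, and the corresponding vertices $\Phi\xi$ are distinct. The functions that are odd under one such $\Phi$ are supported on a finite set and form an invariant subspace for $L_\xi$. Hence $\delta_\xi-\delta_{\Phi\xi}$ is a sum of finitely supported eigenfunctions. These vectors converge weakly to $\delta_\xi$, which therefore lies in the closed span of such eigenfunctions.

The group is countable and preserves $d\xi$, so for almost every $\xi$ the same holds at every vertex of $\Gamma_\xi$. The Gram--Schmidt process in each eigenspace then gives the basis. The eigenvalues are eigenvalues of finite integer matrices, so $\chi=\int\mu_\xi\,d\xi$ is carried by a countable set.
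\end{proof}

For preperiodic sequences the reflections have the opposite effect. By pushing an eigenfunction down the tower of coverings in two ways, we show that it would have to resemble its own mirror image.

\begin{theorem}\label{thm:noeig}
Let $\nu$ be preperiodic and let $W$ be as in Lemma~\ref{lem:W}. If $WW$ occurs infinitely often in $\xi$, then $L_\xi$ has no eigenvalues.
\end{theorem}
\begin{proof}
Suppose $L_\xi\psi=\lambda\psi$ with $\|\psi\|=1$. Let $\psi_n$ be the restriction of $\psi$ to the $n$-cell of $\xi$, regarded as a function on $\Gamma_n$. Call $n$ \emph{terminal} if $W$ occurs in $\xi$ starting at position $n+1$. For such $n$ the only edge leaving the $n$-cell of $\xi$ starts at $b_n(1)$ and stays in the $(n+1)$-cell. So the cells of $\xi$ exhaust $\Gamma_\xi$, we have $\|\psi_n\|\to1$, and
\begin{equation}\label{eq:term}
(L_n-\lambda)\psi_n\in\mathbb C\,\delta_{b_n(1)}\qquad\text{for terminal }n.
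\end{equation}

Suppose first that $\lambda\in\spec L_{n_0}$, and let $n>n_0$ be terminal. The eigenvalue $\lambda$ of $L_n$ is simple, and its eigenfunction $\phi$ is even under the reflection. Also $\phi(b_n(1))\ne0$, since otherwise $\lambda$ would be a root of both $c_n$ and $\gamma_{n+1}$, contrary to Proposition~\ref{prop:simple}. Pairing~\eqref{eq:term} with $\phi$ gives $(L_n-\lambda)\psi_n=0$. So $\psi_n$ is even and $\|\psi_{n-1}\|^2\le\frac12$, which is false for large $n$.

Now suppose that $\lambda$ lies in no $\spec L_n$. The operator $\pi f(u)=f(u0)+f(u1)$ satisfies $\pi L_{n+1}=L_n\pi$, and $\pi\delta_{b_{n+1}(j)}=\delta_{b_n(\sigma j)}$ by~\eqref{eq:b}. Let $R=|W|$. There are arbitrarily large $n$ for which both $n$ and $n+R$ are terminal. For these put $m=n-l+1$ and consider the functions
\[
f=\pi^{l-1}\psi_n,\qquad g=\pi^{R+l-1}\psi_{n+R}
\]
on $\Gamma_m$. We have $\sigma^{l-1}1=l$, and $\sigma^{R+l-1}1=l+k$ because $k$ divides $R$. By~\eqref{eq:term}, $f$ is a multiple of $(L_m-\lambda)^{-1}\delta_{b_m(l)}$ and $g$ is a multiple of $(L_m-\lambda)^{-1}\delta_{b_m(l+k)}$. The vertices $b_m(l)=b_{m-1}(l+1)\nu_l$ and $b_m(l+k)=b_{m-1}(l+1)\nu_{l+k}$ are exchanged by the reflection. Hence $g$ and the reflection of $f$ are linearly dependent.

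On the other hand, $\pi$ has been applied a bounded number of times, and the norm of $\psi$ outside the $(m-1)$-cell of $\xi$ tends to zero. So $f$ and $g$ both have norm $1+o(1)$ on the half $\Gamma_{m-1}\xi_m$ and norm $o(1)$ on the other half. The reflection exchanges these halves, and we have a contradiction.
\end{proof}

We can now state the classification, with the two excluded polynomials restored.

\begin{theorem}\label{thm:main}
Let $z^2+c$ be post-critically finite, and consider the Schreier graphs of its iterated monodromy group with the generators of Section~\ref{sec:graphs}.
\begin{enumerate}[(1)]
\item If $c\in\{0,-2\}$, then $\chi$ is absolutely continuous and $L_\xi$ has purely absolutely continuous spectrum for almost every $\xi$.
\item If $0$ is periodic and $c\ne0$, then $\chi$ is purely atomic and, for almost every $\xi$, $L_\xi$ has pure point spectrum with a basis of finitely supported eigenfunctions.
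\item If $0$ is strictly preperiodic and $c\ne-2$, then $\chi$ is purely singular continuous and $L_\xi$ has purely singular continuous spectrum for almost every $\xi$.
\end{enumerate}
\end{theorem}
\begin{proof}
In the first case almost every $\Gamma_\xi$ is the line $\mathbb Z$ and the result is classical. The second is Theorem~\ref{thm:pp}. In the third, Theorem~\ref{thm:KNS} gives the statement about $\chi$ and provides a Lebesgue null set that carries $\chi=\int\mu_\xi\,d\xi$. This set carries $\mu_\xi$ for almost every $\xi$, and hence carries the spectral measures at all vertices of almost every $\Gamma_\xi$. Almost every $\xi$ contains $WW$ infinitely often, so Theorem~\ref{thm:noeig} excludes eigenvalues.
\end{proof}

\begin{corollary}
For the iterated monodromy group of $z^2+\ii$, the spectrum of every orbital Schreier graph is a Cantor set of Lebesgue measure zero and the KNS measure is singular continuous. If $1111$ occurs infinitely often in $\xi$, then $L_\xi$ has purely singular continuous spectrum.
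\end{corollary}
\begin{proof}
The sequence $\nu=0(01)^\infty$ has $l=1$ and $k=2$, so it is not of Chebyshev type. Every word $\nu_t\dotsm\nu_1$ with $t\geq1$ begins with $0$ or $10$, so we may take $W=11$. Now apply Theorems~\ref{thm:KNS}, \ref{thm:cantor} and~\ref{thm:noeig}.
\end{proof}

\end{document}
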